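\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\def \rn {\mathbb{R}^n}
\def \rr {\mathbb{R}}
\def \zz {\mathbb{Z}}
\def \crit {2^\star}
\def \eps {\epsilon}
\def \ballp {B_1(0)\setminus\{0\}}
\def \rnp {\rn\setminus\{0\}}
\def \jz {\langle z\rangle}
\def \one {\mathbf{1}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}[section]

\title[Runge approximation for the Yamabe equation]{Runge approximation and universal singularities for sign-changing solutions to the Yamabe equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35J91; Secondary 35A35, 35B08, 35B33}

\begin{document}

\begin{abstract}
We consider solutions to $-\Delta u=|u|^{4/(n-2)}u$ with no restriction on sign, size or energy. For all large $n$, we prove that they satisfy Runge's theorem under the same necessary and sufficient topological condition as harmonic functions. In particular, every solution in a ball is a locally uniform limit of entire solutions. We also prove that entire solutions are dense in $L^q_{\rm loc}(\rn)$ exactly when $q<(n+2)/(n-2)$, and that the equation can be solved on every open set with every locally bounded source. It follows that the Caffarelli--Gidas--Spruck classification has no analogue for sign-changing solutions: at a generic isolated singularity, every solution in the complement of a half-line occurs as a blow-up profile.
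\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Omega$ be an open subset of $\rn$, $n\geq 3$, and let $\crit:=\frac{2n}{n-2}$. We study the Yamabe equation
\begin{equation}\label{eq:u}
-\Delta u=|u|^{\crit-2}u\hbox{ in }\Omega.
\end{equation}
By a solution, we mean a real, locally bounded distributional solution. Solutions are of class $C^3$, and a sequence of solutions that converges locally uniformly converges in $C^2_{\rm loc}$. We ask which behaviors a solution can have near an isolated singularity, or near infinity, when it is allowed to change sign.

\medskip\noindent For positive solutions, the answer is due to Caffarelli--Gidas--Spruck \cite{cgs}. A positive entire solution is a standard bubble. Near a non-removable singularity at $0$, the function $|x|^{\frac{n-2}{2}}u$ is asymptotic to a periodic function of $\ln|x|$. Korevaar--Mazzeo--Pacard--Schoen \cite{kmps} based this theory on the Pohozaev integral
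\begin{equation}\label{def:poho}
P(u,O):=\int_{\partial O}\left[(x,\nu)\left(\frac{|\nabla u|^2}{2}-\frac{|u|^{\crit}}{\crit}\right)-\left((x,\nabla u)+\frac{n-2}{2}u\right)\partial_\nu u\right]d\sigma,
\end{equation}
which vanishes for small balls $O$ around $0$ exactly when the singularity is removable. Equation \eqref{eq:u} is the case $s=\mu=0$ of the family $-\Delta u=|x|^{-s}u^{\crit(s)-1}-\mu u^q$, where $\crit(s):=\frac{2(n-s)}{n-2}$. For $s\in(0,2)$, $\mu>0$ and $1<q\neq\crit-1$, C\^{\i}rstea--Robert \cite{cr} proved that a positive singular solution has one of three profiles, one of which is an infinite sum of bubbles. The existence of these profiles is studied in C\^{\i}rstea--Robert--V\'etois \cite{crv}.

\medskip\noindent Positivity enters these results through the maximum principle, the Harnack inequality and moving planes. One could hope that removing it would only lengthen the list of profiles. We show that in high dimensions there is no such list, because solutions to \eqref{eq:u} have the approximation property of harmonic functions.

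\begin{thm}\label{thm:1} There exists $n_0$ such that the following holds for all $n\geq n_0$. For open sets $\Omega'\subset\Omega\subset\rn$, these two statements are equivalent:

\smallskip $\bullet$ Every solution to \eqref{eq:u} in $\Omega'$ is the limit in $C^2_{\rm loc}(\Omega')$ of solutions in $\Omega$.

\smallskip $\bullet$ The set $\Omega\setminus\Omega'$ has no compact connected component.
\end{thm}

\noindent There is no smallness assumption on the solution to be approximated. Theorem \ref{thm:1} comes from a stronger result, in which we add a source and also prescribe the approximating solution in the rest of $\Omega$. We say that a compact set $K\subset\Omega$, possibly empty, is {\it full in $\Omega$} if no component of $\Omega\setminus K$ is relatively compact in $\Omega$.

\begin{thm}\label{thm:2} Let $n\geq n_0$ and $1\leq q<\crit-1$. Let $\Omega\subset\rn$ be open, let $K$ be full in $\Omega$ and let $F\in L^\infty_{\rm loc}(\Omega)$. Assume that $u_0\in L^q_{\rm loc}(\Omega)$ is, in a neighborhood of $K$, a locally bounded solution to
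\begin{equation}\label{eq:F}
\Delta u+|u|^{\crit-2}u=F.
\end{equation}
Then for every $\delta>0$ and every positive $w\in C(\Omega)$, there is a locally bounded solution $u$ to \eqref{eq:F} in $\Omega$ such that
$$\|u-u_0\|_{L^\infty(K)}+\|w(u-u_0)\|_{L^q(\Omega)}<\delta.$$
\end{thm}

\noindent{\it Remark:} With $K=\emptyset$, we see that \eqref{eq:F} is solvable on every open set for every $F\in L^\infty_{\rm loc}$, and that its solutions are dense in $L^q_{\rm loc}$. The range of $q$ is sharp, since a limit of solutions in $L^{\crit-1}_{\rm loc}$ satisfies the equation in the sense of distributions. The sign of the nonlinearity is essential: the only entire solution to $\Delta u=|u|^{\crit-2}u$ is $0$, see Brezis \cite{brezis}.

\medskip\noindent We now return to isolated singularities. We fix $q\in[1,\crit-1)$ and a closed half-line $\ell_0$ starting at $0$, and we write $u_r(x):=r^{\frac{n-2}{2}}u(rx)$.

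\begin{defi} A solution $u$ to \eqref{eq:u} in $\ballp$ has a universal singularity at $0$ if the following two properties hold.

\smallskip\noindent {\rm (U1)} For every solution $v$ to \eqref{eq:u} in $\rn\setminus\ell_0$, there are $r_k\to0$ such that $u_{r_k}\to v$ in $C^2_{\rm loc}(\rn\setminus\ell_0)$.

\smallskip\noindent {\rm (U2)} For every $v\in L^q_{\rm loc}(\rnp)$, there are $r_k\to0$ such that $u_{r_k}\to v$ in $L^q_{\rm loc}(\rnp)$.
\end{defi}

\begin{thm}\label{thm:3} Let $n\geq n_0$ and let $\varphi:(0,1)\to(0,\infty)$ be continuous. Endow the set of solutions to \eqref{eq:u} in $\ballp$ with the topology of locally uniform convergence. Then the solutions that have a universal singularity and satisfy
\begin{equation}\label{growth}
\limsup_{x\to0}\frac{u(x)}{\varphi(|x|)}=+\infty,\qquad\liminf_{x\to0}\frac{u(x)}{\varphi(|x|)}=-\infty
\end{equation}
contain a dense $G_\delta$ subset. Moreover, some of them extend to solutions in $\rnp$ with $u=O(|x|^{2-n})$ at infinity and $P(u,B_r(0))=0$ for all $r>0$.
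\end{thm}

\noindent The table compares the two settings for $n\geq n_0$.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & {\bf positive} & {\bf sign-changing}\\
\hline
entire solutions & bubbles & dense in $L^q_{\rm loc}$\\
\hline
growth at $0$ & $O(|x|^{-\frac{n-2}{2}})$ & arbitrarily fast\\
\hline
blow-up limits & one, up to dilation & possibly all solutions in $\rn\setminus\ell_0$\\
\hline
$P=0$ & removable & possibly universal\\
\hline
\end{tabular}
\end{center}

\medskip\noindent The proofs need $n$ to be large, and we have not computed $n_0$. We do not know whether the theorems hold for every $n\geq3$, or for the equations of \cite{cr} with $s>0$.

\medskip\noindent Cutting off a local solution creates a source term, which we want to replace by many small bubbles. The Pohozaev identity is the obstacle: an isolated small bubble can only sit near a point where the surrounding function and its gradient vanish. We therefore group the bubbles into sheets whose internal interactions are much stronger than their interaction with the surroundings. A sheet is a rescaled copy of a sign-changing solution $W$ that is periodic along a $3$-plane and behaves like a nonzero multiple of the fundamental solution in the normal variables. On a region of size $R$, we invert the linearized operator at $W$ with a loss $R^{32}$. The exponent does not depend on $n$. At scale $\eps\simeq 1/R$, a bounded function perturbs a sheet by a relative amount $\eps^{(n-2)/2}$, which beats this loss when $n$ is large. Many parallel sheets then replace a source that is constant on a slab. The support theorem for the Radon transform and the Kelvin transform give all other sources.

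\medskip\noindent For linear elliptic equations, Theorem \ref{thm:1} is the theorem of Lax \cite{lax} and Malgrange \cite{malgrange}. The linear theory has been used to construct small solutions to semilinear equations, as in Enciso--Peralta-Salas \cite{ep}. The closest nonlinear work we know of is the recent preprint \cite{plap} on Runge approximation for the $p$-Laplace equation. Sign-changing entire solutions to \eqref{eq:u} of finite energy were constructed by Ding \cite{ding}, del Pino--Musso--Pacard--Pistoia \cite{dmpp}, Medina--Musso \cite{mm} and Li--Sun \cite{ls}, among others. Radial sign-changing singular solutions are described in Benguria--Dolbeault--Esteban \cite{bde}. For positive singular solutions of arbitrarily fast growth in the presence of a variable coefficient, see Du--Yang--Yang \cite{dyy} and the references there.

\medskip\noindent Several of our tools have well-known origins. Balanced infinite configurations of bubbles go back to Schoen \cite{schoen}, and Li--Wei--Xu \cite{lwx} constructed lattices of positive bubbles for a periodic coefficient. Producing a macroscopic term from many thin objects is the idea of Cioranescu--Murat \cite{cm}. We split the equation into inner and outer problems as in del Pino--Kowalczyk--Wei \cite{dkw}. Our use of the top coefficient of a Bloch determinant is related to the argument of Thomas \cite{thomas}. Section \ref{sec:general} adapts Runge's shifting of poles, and Theorem \ref{thm:3} is modeled on Birkhoff's universal entire functions \cite{birkhoff}.

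\medskip\noindent Section \ref{sec:lattice} describes the lattice that carries the bubbles, and Section \ref{sec:aux} contains the linear theory modulo approximate kernels. The solution $W$ is built in Section \ref{sec:W1}, and its linearization is inverted in Section \ref{sec:W2}. Sections \ref{sec:cyl} and \ref{sec:general} show how to absorb sources. Theorems \ref{thm:1} and \ref{thm:2} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:3} in Section \ref{sec:sing}.

\medskip\noindent{\bf Notation.} We assume that $n\geq200$. The dimension is required to be larger only in Section \ref{sec:lattice} and in Step 3 of Section \ref{sec:W2}. We set
$$N:=n-2,\quad\beta:=\frac N2,\quad p:=\crit-1=1+\frac2\beta,\quad m:=n-3,$$
and we write $x=(y,z)\in\rr^3\times\rr^m$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$. We also set
$$\omega(x):=\jz^{2-m},\qquad\kappa:=(m-2)(p-1)\in(3,4),\qquad\hbox{so that }\omega^{p-1}=\jz^{-\kappa}.$$
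After multiplying $u$ and $F$ by a constant, we may work with the nonlinearity $f(t):=nN|t|^{p-1}t$. Then $U(x):=\langle x\rangle^{-N}$ solves $-\Delta U=f(U)$. Let $\mathcal N(s,t):=f(s+t)-f(s)-f'(s)t$. Since $1<p<3/2$,
\begin{equation}\label{ineq:f}
|f'(s+t)-f'(s)|\leq C|t|^{p-1},\qquad|\mathcal N(s,t)|\leq C\min\left\{|t|^p,\,|s|^{p-\frac32}|t|^{\frac32}\right\}.
\end{equation}
We denote by $G$ the Newtonian potential operator of $\rn$, and by $\mathcal G(z)$ the fundamental solution of $-\Delta$ in $\rr^m$. On functions of $z$ alone, $G$ is the convolution with $\mathcal G$, so that
\begin{equation}\label{ineq:G}
G(\jz^{-\nu})\leq C\jz^{2-\min\{\nu,m\}}\quad\hbox{for }\nu>2,\ \nu\neq m.
\end{equation}
Finally, $[\Delta,\chi]\phi:=2\nabla\chi\cdot\nabla\phi+\phi\Delta\chi$. Constants may depend on $n$ unless they are called absolute.

\section{A balanced lattice of point charges}\label{sec:lattice}
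Let $\Pi\subset\rr^2$ be the closed disk of center $(\sqrt2,\sqrt2)$ and radius $1/10$. For $(\sigma,\tau)\in\Pi$, we set $b:=\tau^{-1/N}\in(9/10,1)$ and
$$\Lambda:=\{(k_1,k_2,bk_3,0)\in\rr^3\times\rr^m:\ k\in\zz^3,\ k_1k_2\hbox{ even}\}.$$
A site $a\in\Lambda$ carries the charge $e_a:=\sigma$ if $k_1$ and $k_2$ are both even, and $e_a:=-1$ otherwise. The period lattice is $2\zz\times2\zz\times b\zz$. A period cell contains three sites, with total charge $\sigma-2<0$. We define
$$H(x):=\sum_{a\in\Lambda}e_a|x-a|^{-N},\qquad H_a(x):=\sum_{a'\neq a}e_{a'}|x-a'|^{-N}.$$
Let $\mathfrak S$ be the group of isometries of $\rn$ that preserve the sites and their charges. It contains $O(m)$, the exchange of $y_1$ and $y_2$, and the reflections $x_j\mapsto2a_j-x_j$ for $a\in\Lambda$ and $1\leq j\leq n$. It has two orbits on $\Lambda$, those of $a^+:=0$ and $a^-:=(1,0,\dots,0)$.

\begin{lem}\label{lem:degree} For $n$ large, the map $(\sigma,\tau)\mapsto(H_{a^+}(a^+),H_{a^-}(a^-))$ does not vanish on $\partial\Pi$ and has nonzero degree on $\Pi$.
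\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:degree}] Each site has two neighbors of the same charge at distance $b$. At distance $1$, the site $a^+$ has four neighbors of charge $-1$, and $a^-$ has two of charge $\sigma$. All other distances exceed $4/3$. The map is therefore
$$(2\sigma\tau-4,\ 2\sigma-2\tau)+O\left((3/4)^N\right),$$
with an absolute constant. The first term vanishes only at the center of $\Pi$, where its Jacobian is nonzero.\end{proof}

\begin{lem}\label{lem:nodal} For $n$ large and $(\sigma,\tau)\in\Pi$, the functions $H$ and $\nabla H$ have no common zero in $\rn\setminus\Lambda$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:nodal}] For $t>0$, let $\vartheta_t(s):=\sum_{k\in\zz}e^{-t(s-2k)^2}$ and $\eta:=e^{-\pi^2/(4t)}$. By Poisson summation and Jacobi's triple product, there is $c(t)>0$ such that
$$\vartheta_t(s)=c(t)\prod_{k\geq1}\left(1+2\eta^{2k-1}\cos(\pi s)+\eta^{4k-2}\right).$$
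Hence $\vartheta_t'<0$ on $(0,1)$, and $r_t(s):=\vartheta_t(1-s)/\vartheta_t(s)$ increases on $[0,1]$. The product also shows that $r_t(0)$ decreases strictly from $1$ to $0$ as $t$ goes from $0$ to $\infty$. Writing $|x-a|^{-N}$ as an integral of Gaussians, we get
$$H(x)=\frac1{\Gamma(\beta)}\int_0^\infty t^{\beta-1}e^{-t|z|^2}\Big(\sum_{k\in\zz}e^{-t(y_3-bk)^2}\Big)\Theta_t(y_1,y_2)\,dt,$$
where $\Theta_t:=\vartheta_t(y_1)\vartheta_t(y_2)\left(\sigma-r_t(y_1)-r_t(y_2)\right)$. By symmetry, we may assume that $0\leq y_2\leq y_1\leq1$. Recall that $1<\sigma<2$.

\smallskip\noindent{\bf Case 1: $y_1+y_2\geq1$.} Then $r_t(y_1)+r_t(y_2)\geq r_t(y_2)^{-1}+r_t(y_2)\geq2$ for all $t$. Thus $H(x)<0$.

\smallskip\noindent{\bf Case 2: $y_1+y_2<1$ and $y_1>0$.} Then $y_1<1$ and $y_2<1/2$, so that
$$\partial_{1}\Theta_t=\vartheta_t'(y_1)\left(\sigma\vartheta_t(y_2)-\vartheta_t(1-y_2)\right)+\vartheta_t'(1-y_1)\vartheta_t(y_2)<0$$
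for all $t$. Thus $\partial_1H(x)<0$.

\smallskip\noindent{\bf Case 3: $y_1=y_2=0$.} There is $t_0>0$ such that $\Theta_t(0,0)$ has the sign of $t-t_0$. If $z\neq0$, this gives $\partial H/\partial(|z|^2)+t_0H<0$, so $H$ and $\nabla H$ cannot both vanish. If $z=0$, a positive charge lies within distance $1/2$ of $x$, and all negative charges are at distance at least $1$. Hence $H(x)\geq2^N-C$ with an absolute $C$, which is positive for $n$ large.\end{proof}

\section{Auxiliary results for the linearized operator}\label{sec:aux}
For $\lambda>0$ small and $a\in\Lambda$, we set $\lambda_a:=|e_a|^{1/\beta}\lambda$ and
$$U_a(x):=\frac{e_a\lambda^\beta}{(\lambda_a^2+|x-a|^2)^{\beta}}=\pm\lambda_a^{-\beta}U\left(\frac{x-a}{\lambda_a}\right),\qquad d(x):=\min\{1,\lambda+{\rm dist}(x,\Lambda)\}.$$
We fix a radial $\chi\in C_c^\infty(B_{1/3}(0))$ equal to $1$ on $B_{1/6}(0)$. The functions $\chi_a:=\chi(\cdot-a)$ have disjoint supports. The generators of dilations and translations are
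$$X_{a,0}:=(x-a)\cdot\nabla+\beta,\qquad X_{a,j}:=\partial_j\quad(1\leq j\leq n).$$
For $0\leq j\leq n$, we set $E_j:=\one_{B_1(0)}X_{0,j}U$ and $E_{a,j}(x):=\lambda_a^{-4}E_j((x-a)/\lambda_a)$.

\medskip\noindent A {\it weight} will be either $\gamma=\omega$, or $\gamma=\langle\cdot-a\rangle^{-40}$ for some $a\in\Lambda$. Every weight satisfies
\begin{equation}\label{ineq:weight}
G(\jz^{-3}\gamma)\leq C\gamma.
\end{equation}
For $\omega$, this is \eqref{ineq:G}. For $\langle x\rangle^{-40}$ and $|x|\geq1$, the part of the integral over $|x'|\geq|x|/2$ is at most $C|x|^{-40}\sup G(\jz^{-3})$, and the remaining part is at most $C|x|^{2-n}|x|^{n-43}$. We define
$$\|g\|_\gamma:=\sup_{\rn}d^4\jz^3\gamma^{-1}|g|.$$

\begin{prop}\label{prop:T} Let $C_0>0$, and let $V$ be a real function such that
\begin{equation}\label{hyp:V}
|V|\leq C_0\lambda^2d^{-4}\jz^{-3}\hbox{ in }\rn,\qquad|V-f'(U_a)|\leq C_0\lambda^2\hbox{ in each }B_{1/3}(a).
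\end{equation}
For $\lambda$ small, there is a linear operator $T$, the same for all weights $\gamma$, such that
$$(-\Delta-V)Tg=g+\sum_{a,j}c_{a,j}E_{a,j},\quad|Tg|\leq C\|g\|_\gamma d^{-2}\gamma,\quad|c_{a,j}|\leq C\|g\|_\gamma\gamma(a).$$
If $g$ vanishes on all the balls $B_{1/6}(a)$, then
\begin{equation}\label{est:TG}
|Tg-Gg|\leq C\lambda^2\|g\|_\gamma d^{-2}\gamma.
\end{equation}
If $V$ is $\mathfrak S$-invariant, then $T$ commutes with $\mathfrak S$. The constants and the threshold for $\lambda$ depend only on $n$ and $C_0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:T}] We start with one bubble. The map $\phi\mapsto G(f'(U)\phi)$ is compact on $\langle x\rangle^{-2}L^\infty(\rn)$. By iteration, its fixed points decay like $|x|^{-N}$. They are thus spanned by the $X_{0,j}U$, by the nondegeneracy of $U$ (see Bianchi--Egnell \cite{be}). The Fredholm alternative then shows that for $|g|\leq\langle x\rangle^{-4}$, there are unique $c_j$ and $\phi\in\langle x\rangle^{-2}L^\infty$ such that
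$$-\Delta\phi-f'(U)\phi=g+\sum_jc_jE_j,\qquad\int\phi E_j\,dx=0\quad(0\leq j\leq n).$$
They satisfy $|c_j|+\langle x\rangle^2|\phi|+\langle x\rangle^3|\nabla\phi|\leq C$.

\smallskip\noindent Now let $\|g\|_\gamma\leq1$. Rescaling this result, we get functions $\phi_a$ with
$$-\Delta\phi_a-f'(U_a)\phi_a=\one_{B_{1/6}(a)}g+\sum_jc_{a,j}E_{a,j}.$$
On $B_{1/3}(a)$, we have $|c_{a,j}|+d^2|\phi_a|+d^3|\nabla\phi_a|\leq C\gamma(a)$. We set
$$\tilde g:=\one_{\rn\setminus\bigcup_aB_{1/6}(a)}\,g+\sum_a[\Delta,\chi_a]\phi_a,\qquad T_0g:=\sum_a\chi_a\phi_a+G\tilde g.$$
Then $|\tilde g|\leq C\jz^{-3}\gamma$, and \eqref{ineq:weight} gives $|G\tilde g|\leq C\gamma$. Moreover,
$$(-\Delta-V)T_0g=g+\sum_{a,j}c_{a,j}E_{a,j}-\mathcal Eg,\qquad\mathcal Eg:=\sum_a(V-f'(U_a))\chi_a\phi_a+VG\tilde g.$$
By \eqref{hyp:V}, $\|\mathcal Eg\|_\gamma\leq C\lambda^2$. We take $T:=T_0\sum_{k\geq0}\mathcal E^k$. If $g$ vanishes on the balls $B_{1/6}(a)$, then $T_0g=Gg$, which gives \eqref{est:TG}. When $V$ is $\mathfrak S$-invariant, each operation above commutes with $\mathfrak S$.\end{proof}

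\section{A periodic solution, Part I: construction}\label{sec:W1}

\begin{prop}\label{prop:W} For $n$ large, there are a sequence $\lambda\to0$, corresponding parameters $(\sigma,\tau)$ converging in $\Pi$, and $\mathfrak S$-invariant solutions $W$ to $-\Delta W=f(W)$ in $\rn$ with the following properties.

\smallskip\noindent$\bullet$ The potential $V:=f'(W)$ satisfies \eqref{hyp:V} with $C_0$ independent of $\lambda$. With $H$ and $\Lambda$ given by the limiting parameters, $\lambda^{-\beta}W\to H$ in $C^2_{\rm loc}(\rn\setminus\Lambda)$. At each site, $\lambda_a^\beta W(a+\lambda_a\cdot)\to\pm U$ in $C^1_{\rm loc}(\rn)$.

\smallskip\noindent$\bullet$ For each $\lambda$ in the sequence, there are $c_0\neq0$ and $C>0$ such that
\begin{equation}\label{asymp:W}
|W|\leq C\omega,\qquad W(y,z)=(c_0+o(1))\,\mathcal G(z)\hbox{ as }|z|\to\infty,\hbox{ uniformly in }y,
\end{equation}
\begin{equation}\label{int:W}
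\int_{B_1(x)}|W|^{p-\frac32}\,dx'\leq C\omega(x)^{p-\frac32}\hbox{ for all }x\in\rn.
\end{equation}
\end{prop}

\noindent{\it Proof of Proposition \ref{prop:W}:} There are three steps.

\medskip\noindent{\bf Step 1:} We solve the equation modulo the $E_{a,0}$, for every $(\sigma,\tau)\in\Pi$.

\smallskip\noindent Let $W_0:=\sum_aU_a$. Then $|W_0|\leq C\lambda^\beta d^{-N}\omega$ in $\rn$, and $|W_0-U_a|\leq C\lambda^\beta$ in $B_{1/3}(a)$. By \eqref{ineq:f}, the potential $f'(W_0)$ satisfies \eqref{hyp:V}, and
$$g_*:=\lambda^{-\beta-2}\Big(f(W_0)-\sum_af(U_a)\Big)\quad\hbox{satisfies}\quad\|g_*\|_\omega\leq C.$$
With $T$ associated to $f'(W_0)$, we consider the equation
$$\phi=T\left(g_*+\lambda^{-\beta-2}\mathcal N(W_0,\lambda^{\beta+2}\phi)\right).$$
We have $\lambda^{(\beta+2)(p-1)}\leq\lambda^2$ and $(d^{-2}\omega)^p\leq d^{-4}\jz^{-3}\omega$. Hence, on bounded subsets of $d^{-2}\omega L^\infty$, the nonlinear term has size and Lipschitz constant $O(\lambda^2)$ for the norm $\|\cdot\|_\omega$. The contraction principle gives an $\mathfrak S$-invariant fixed point $\phi$. The function $W:=W_0+\lambda^{\beta+2}\phi$ satisfies
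\begin{equation}\label{est:W}
|W-W_0|\leq C\lambda^{\beta+2}d^{-2}\omega,\qquad-\Delta W-f(W)=\lambda^{\beta+2}\sum_{a,j}c_{a,j}E_{a,j},
\end{equation}
with bounded $c_{a,j}$. By symmetry, $c_{a,j}=0$ for $j\geq1$, and $c_{a,0}$ depends only on the orbit of $a$.

\smallskip\noindent For fixed $\lambda$, the numbers $c_{a^\pm,0}$ are continuous on $\Pi$. Indeed, $T_0$, $\mathcal E$ and the multipliers are jointly continuous in $(\sigma,\tau)$ and $g$, for $L^1_{\rm loc}$ convergence with bounded weighted norms. The Neumann series and the Picard iteration converge uniformly in the parameters.

\medskip\noindent{\bf Step 2:} We claim that for $\lambda$ small, $c_{a^+,0}=c_{a^-,0}=0$ at some point of $\Pi$.

\smallskip\noindent{\it Proof of the claim:} Let $\lambda\to0$ along any sequence with converging parameters, and let $a=a^\pm$. Up to a subsequence, $c_{a,0}\to c$ and $\lambda_a^2\phi(a+\lambda_a\cdot)\to\phi_\infty$ in $C^1_{\rm loc}$, with $|\phi_\infty|\leq C\langle x\rangle^{-2}$. Since $\lambda^{-\beta}(W_0-U_a)(a+\lambda_a\cdot)\to H_a(a)$ locally uniformly, the limit equation is
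$$-\Delta\phi_\infty-f'(U)\phi_\infty=|e_a|^{2/\beta}H_a(a)f'(U)+cE_0.$$
We multiply by $X_{0,0}U\sim-\beta|x|^{-N}$ and integrate. The boundary terms tend to $0$, and we find
$$c\int E_0^2\,dx=-|e_a|^{2/\beta}H_a(a)\int f'(U)X_{0,0}U\,dx.$$
The last integral equals $-\int\Delta(X_{0,0}U)\,dx$, which is negative. Thus $c_{a^\pm,0}$ converges uniformly on $\Pi$ to $H_{a^\pm}(a^\pm)$ times a positive continuous function. Lemma \ref{lem:degree} gives the claim.

\medskip\noindent We choose such parameters, and a sequence $\lambda\to0$ along which they converge. The first group of properties follows from \eqref{est:W}, \eqref{ineq:f} and interior elliptic estimates.

\medskip\noindent{\bf Step 3:} We claim that \eqref{asymp:W} and \eqref{int:W} hold for $\lambda$ small.

\smallskip\noindent{\it Proof of the claim:} The bound $|W|\leq C\omega$ follows from \eqref{est:W}. Comparing the sum over each of the three sublattices with an integral, we find that $\lambda^{-\beta}|z|^{m-2}W_0$ tends to a positive multiple of $\sigma-2$ as $|z|\to\infty$, uniformly in $y$ and $\lambda$. By \eqref{est:W}, there are $c,R_1>0$ independent of $\lambda$ such that
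\begin{equation}\label{sign:W}
W\leq-c\lambda^\beta\omega\hbox{ for }|z|\geq R_1.
\end{equation}
Liouville's theorem gives $W=G(f(W))$. The function $f(W)$ is periodic in $y$ and is $O(\jz^{-m-1})$. The periodized Newtonian kernel is asymptotic to $\mathcal G(z)/(4b)$ as $|z|\to\infty$. This gives the expansion in \eqref{asymp:W}, and $c_0\neq0$ by \eqref{sign:W}.

\smallskip\noindent Since $|W-U_a|\leq C\lambda^\beta$ in $B_{1/3}(a)$, the function $W$ has no zero within a fixed distance of $\Lambda$. With \eqref{sign:W}, this confines its zeros, modulo periods, to a fixed compact subset of $\rn\setminus\Lambda$. Lemma \ref{lem:nodal} and the convergence of $\lambda^{-\beta}W$ show that $\nabla W\neq0$ on $\{W=0\}$. As $p-\frac32>-1$, the function $|W|^{p-3/2}$ is locally integrable. Periodicity and \eqref{sign:W} now give \eqref{int:W}. The proof of Proposition \ref{prop:W} is complete.\qed

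\section{A periodic solution, Part II: a polynomial estimate}\label{sec:W2}
Let $V:=f'(W)$ and $L:=-\Delta-V$. We make no claim that $L$ is invertible. We solve $L\phi=g$ only in the region $|y|<R$, with no boundary condition. For $R\geq1$, we set
$$\omega_R:=1+R^{32}\omega,\qquad\|g\|_{*,R}:=\sup_{x\in\rn}\jz^\kappa\left(\frac{|g(x)|}{\omega_R(x)}+\int_{B_1(x)}|g|\,dx'\right).$$

\begin{prop}\label{prop:S} For $n$ large, one of the solutions $W$ of Proposition \ref{prop:W} has the following property. For every $R\geq1$, there is a linear operator $S_R$ such that
$$LS_Rg=g\hbox{ in }\{|y|<R\},\qquad|S_Rg|\leq C_1\|g\|_{*,R}\left(\jz^{2-\kappa}+R^{32}\omega\right),$$
where $C_1$ is independent of $R$ and $g$.
\end{prop}

\noindent{\it Proof of Proposition \ref{prop:S}:} In Steps 1 to 3, we let $\lambda\to0$ along the sequence of Proposition \ref{prop:W}, and we label the sites by their integer coordinates. The value of $\lambda$ is fixed in Step 4. Throughout, $T$ is the operator of Proposition \ref{prop:T} for $V=f'(W)$.

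\medskip\noindent{\bf Step 1: the reduced matrix.} The invariances of the equation give $L(X_{a,j}W)=0$. We set
$$Z_{a,j}:=\lambda^{-\beta}\chi_aX_{a,j}W,\qquad\Phi_{a,j}:=Z_{a,j}-T(LZ_{a,j}).$$
The function $LZ_{a,j}=-\lambda^{-\beta}[\Delta,\chi_a]X_{a,j}W$ is supported in $\{1/6\leq|x-a|\leq1/3\}$. It converges uniformly to $-[\Delta,\chi_a]X_{a,j}H$. We define
$$\mathcal M_{a'j',aj}:=\int Z_{a',j'}\,L\Phi_{a,j}\,dx=\int\Phi_{a,j}\,LZ_{a',j'}\,dx.$$
Proposition \ref{prop:T} with $\gamma=\langle\cdot-a\rangle^{-40}$ gives, uniformly in $\lambda$,
\begin{equation}\label{decay:M}
|\mathcal M_{a'j',aj}|\leq C\langle a-a'\rangle^{-40}.
\end{equation}
For each $a$, the matrix $\left(\int E_{a,j}Z_{a,j'}\,dx\right)_{j,j'}$ is diagonal, by the reflections through $a$. Its diagonal entries are nonzero for $\lambda$ small, since $\lambda_a^\beta W(a+\lambda_a\cdot)\to\pm U$. Therefore, for every site $a'$,
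\begin{equation}\label{test}
\int Z_{a',j'}\sum_{a,j}c_{a,j}E_{a,j}\,dx=0\hbox{ for all }j'\quad\Longrightarrow\quad c_{a',j}=0\hbox{ for all }j.
\end{equation}

\medskip\noindent{\bf Step 2:} Let $c_n:=N|\partial B_1(0)|$ and $s_{a,j}:=e_aX_{a,j}|\cdot-a|^{-N}$. We claim that $\mathcal M\to c_n\mathcal M^0$ entrywise, where
\begin{equation}\label{def:M0}
\mathcal M^0_{a'j',aj}:=\left\{\begin{array}{ll}
e_{a'}\,(X_{a',j'}s_{a,j})(a')&\hbox{ if }a\neq a',\\[2pt]
-e_a\,(X_{a,j}X_{a,j'}H_a)(a)&\hbox{ if }a=a'.
\end{array}\right.
\end{equation}

\smallskip\noindent{\it Proof of the claim:} By \eqref{est:TG}, locally uniformly away from $\Lambda$,
$$\Phi_{a,j}\to\chi_aX_{a,j}H+G\left([\Delta,\chi_a]X_{a,j}H\right)=s_{a,j}.$$
The equality holds because $\chi_aX_{a,j}H-s_{a,j}$ is smooth in $\rn$, tends to $0$ at infinity, and has Laplacian $[\Delta,\chi_a]X_{a,j}H$. Green's formula then gives
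$$\mathcal M_{a'j',aj}\to\{s_{a,j},\,s_{a',j'}+X_{a',j'}H_{a'}\},\qquad\{v,w\}:=\int_{\partial B_{1/7}(a')}(v\partial_\nu w-w\partial_\nu v).$$
The bracket vanishes if $v$ and $w$ are both harmonic in $B_{1/3}(a')$. It also vanishes if they are both harmonic outside $a'$ and tend to $0$ at infinity. Finally, if $v$ is harmonic in $B_{1/3}(a')$, the identity $-\Delta|x|^{-N}=c_n\delta_0$ gives
$$\{v,s_{a',j'}\}=\langle\Delta s_{a',j'},v\rangle=c_ne_{a'}(X_{a',j'}v)(a').$$
These three facts give \eqref{def:M0}.

\medskip\noindent The matrix $\mathcal M$ is invariant under the period lattice. The reflections in the $z$ variables show that its entries vanish when $j\neq j'$ and $\max\{j,j'\}\geq4$. Permuting the $z$ variables shows that the blocks $j=j'\geq4$ are all equal. It is therefore enough to consider $0\leq j,j'\leq4$. We let $a,a'$ range over the three sites with $y=(0,0,0)$, $(1,0,0)$, $(0,1,0)$, and we define the $15\times15$ matrix
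$$\widehat{\mathcal M}(\xi)_{a'j',aj}:=\sum_{k\in\zz^3}\mathcal M_{a'j',\,(a+(2k_1,2k_2,bk_3,0))j}\ e^{ik\cdot\xi},\qquad\xi\in(\rr/2\pi\zz)^3.$$
We define $\widehat{\mathcal M}^0$ in the same way. By \eqref{decay:M} and dominated convergence,
\begin{equation}\label{conv:M}
\widehat{\mathcal M}\to c_n\widehat{\mathcal M}^0\hbox{ in }C^{31}.
\end{equation}

\medskip\noindent{\bf Step 3:} We claim that there is an absolute $c>0$ such that, for $n$ large,
\begin{equation}\label{type}
\max_{0\leq k\leq30}\left|\partial_{\xi_3}^k\det\widehat{\mathcal M}^0(\xi)\right|\geq c\quad\hbox{for all }\xi.
\end{equation}

\smallskip\noindent{\it Proof of the claim:} All constants in this step are absolute. The entries in \eqref{def:M0} are bounded by $CN^2|a-a'|^{-N}$ if $a\neq a'$, and by $CN^2$ if $a=a'$. We separate the pairs of sites with the same $y_3$, the pairs of vertical neighbors, and the other pairs, which are more than $4/3$ apart. This gives
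$$\widehat{\mathcal M}^0(\xi)=A_0(\xi_1,\xi_2)+e^{i\xi_3}A_++e^{-i\xi_3}A_-+\mathcal R(\xi),$$
with $|A_0|+|A_\pm|\leq CN^2$ and $|\partial_{\xi_3}^k\mathcal R|\leq CN^2(3/4)^N$ for $k\leq30$.

\smallskip\noindent The matrix $A_+$ is block diagonal, with one block for each of the three sites. By \eqref{def:M0}, the block of the site $a$ is $e_a^2b^{-N}$ times the direct sum of
$$\begin{pmatrix}-\beta^2&\beta Nb^{-1}\\-\beta Nb^{-1}&N(N+1)b^{-2}\end{pmatrix}\hbox{ for }j\in\{0,3\}\quad\hbox{and}\quad-Nb^{-2}\,{\rm Id}\hbox{ for }j\in\{1,2,4\}.$$
The first matrix has determinant $-\beta^2Nb^{-2}$. Hence $|\det A_+|\geq1$.

\smallskip\noindent The function $\mathcal D:=\det(\widehat{\mathcal M}^0-\mathcal R)$ is a trigonometric polynomial of degree $15$ in $\xi_3$, whose coefficient of $e^{15i\xi_3}$ is $\det A_+$. Consequently,
$$\Big|\prod_{k=-15}^{14}(\partial_{\xi_3}-ik)\,\mathcal D\Big|=30!\,|\det A_+|\geq1.$$
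So \eqref{type} holds for $\mathcal D$. The $\xi_3$-derivatives of order at most $30$ of $\mathcal D-\det\widehat{\mathcal M}^0$ are bounded by $CN^{30}(3/4)^N$, which tends to $0$ as $n\to\infty$. The claim follows.

\medskip\noindent{\bf Step 4:} Using \eqref{conv:M}, we fix $\lambda$ so small that \eqref{test} holds and $\widehat{\mathcal M}$ satisfies \eqref{type} for some $c>0$. From now on, constants may depend on $\lambda$. Let $\Lambda_R:=\{a\in\Lambda:|a|\leq R+1\}$. We claim that for every real family $(\theta_{a,j})_{a\in\Lambda_R,\,0\leq j\leq n}$, there is a real $\alpha\in\ell^2$, depending linearly on $\theta$, such that
\begin{equation}\label{solve:M}
(\mathcal M\alpha)_{a,j}=\theta_{a,j}\hbox{ for }a\in\Lambda_R,\qquad\|\alpha\|_{\ell^2}\leq CR^{32}\|\theta\|_{\ell^\infty}.
\end{equation}

\smallskip\noindent{\it Proof of the claim:} We recall the sublevel estimate (see Carbery--Christ--Wright \cite{ccw}): if a real function on an interval satisfies $|\varphi^{(k)}|\geq c$ with $k\geq1$, then $|\{|\varphi|<t\}|\leq C_k(t/c)^{1/k}$. Fix $(\xi_1,\xi_2)$. Since $\det\widehat{\mathcal M}$ is of class $C^{31}$, we can cut the $\xi_3$-circle into a bounded number of arcs with the following property. On each arc, the real or the imaginary part of one derivative of order at most $30$ is at least $c/4$ in absolute value. For $t<c/4$, we thus have, uniformly in $(\xi_1,\xi_2)$,
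$$\left|\{\xi_3:|\det\widehat{\mathcal M}(\xi)|<t\}\right|\leq Ct^{1/30}.$$
Let $\zeta=(\zeta_{a,j})$ be supported in $\Lambda_R$. Its Fourier series $\hat\zeta$ has degree at most $CR$ in $\xi_3$, so that $\sup_{\xi_3}|\hat\zeta|^2\leq CR\int|\hat\zeta|^2\,d\xi_3$. If $t$ is a small multiple of $R^{-30}$, the set above therefore carries at most half of $\int|\hat\zeta|^2\,d\xi_3$. Outside this set, the singular values of $\widehat{\mathcal M}$ are at least $t/C$. The same is true for the full symbol, which only repeats the block $j=4$. Plancherel's theorem gives
$$\|\zeta\|_{\ell^2}\leq CR^{30}\|\mathcal M^{T}\zeta\|_{\ell^2}.$$
By duality, $\alpha\mapsto(\mathcal M\alpha)|_{\Lambda_R}$ has a linear right inverse of norm at most $CR^{30}$ in $\ell^2$. Since $\Lambda_R$ has at most $CR^3$ elements, \eqref{solve:M} follows.

\medskip\noindent{\bf Step 5: definition of $S_R$.} Let $\|g\|_{*,R}\leq1$. We set $g_k:=(VG)^kg$ and $\phi_1:=\sum_{k=0}^{n-1}Gg_k$, so that $L\phi_1=g-g_n$. We have $|V|\leq C\jz^{-\kappa}$, and \eqref{ineq:G} gives
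$$G(\jz^{-\kappa}\omega_R)\leq C\left(\jz^{2-\kappa}+R^{32}\omega\right)\leq C\omega_R.$$
By induction, $|g_k|\leq C\jz^{-\kappa}\omega_R$. Hence $\phi_1$ satisfies the required bound.

\smallskip\noindent To estimate $g_n$, we use only the integral part of the norm. Let $[g]_{r,\nu}:=\sup_x\jz^\nu\|g\|_{L^r(B_1(x))}$. We split the Newtonian kernel at $|x|=1$. The inner part belongs to $L^{n/(n-1)}$, and the outer part is estimated by \eqref{ineq:G}. With Young's inequality and $\kappa>3$, we get
$$[VGg]_{r',\min\{\nu+1,m+1\}}\leq C[g]_{r,\nu}\qquad\hbox{for }\nu\geq3\hbox{ and }\frac1{r'}=\frac1r-\frac1n\geq0.$$
We start from $[g]_{1,3}\leq1$ and apply this $n$ times. We obtain $\|g_n\|_\omega\leq C$, with $C$ independent of $R$. The numbers
$$\theta_{a,j}:=\int\left(g_nZ_{a,j}-Tg_n\,LZ_{a,j}\right)dx$$
are therefore bounded. With $\alpha$ given by \eqref{solve:M}, we set
$$\phi_2:=Tg_n+\sum_{a,j}\alpha_{a,j}\Phi_{a,j}=\sum_{a,j}\alpha_{a,j}Z_{a,j}+T\Big(g_n-\sum_{a,j}\alpha_{a,j}LZ_{a,j}\Big).$$
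The last sum converges for $\|\cdot\|_\omega$, because $\alpha$ tends to $0$ at infinity. Proposition \ref{prop:T} shows that $|\phi_2|\leq CR^{32}\omega$ and that $L\phi_2-g_n$ is a combination of the $E_{a,j}$. For $a\in\Lambda_R$, the integral of $L\phi_2-g_n$ against $Z_{a,j}$ is $(\mathcal M\alpha)_{a,j}-\theta_{a,j}=0$. By \eqref{test}, $L\phi_2=g_n$ in $\{|y|<R\}$. We take $S_Rg:=\phi_1+\phi_2$.\qed

\section{Absorption of a cylindrical source}\label{sec:cyl}
We fix $n_0$ so that the previous sections apply to all $n\geq n_0$. From now on, $n\geq n_0$ and $q\in[1,p)$ are fixed, and $W$ is the solution of Proposition \ref{prop:S}.

\begin{defi} Let $D\subset\rn$ be bounded and open, and let $K\subset\rn$ be compact. A function $F\in L^\infty(D)$ is $(D,K)$-absorbable if, for every $h\in L^\infty(D)$ and every $\delta>0$, there is $v\in L^\infty(D)$ such that
\begin{equation}\label{eq:v}
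\Delta v+f(h+v)-f(h)=F\hbox{ in }D,
\end{equation}
\begin{equation}\label{small:v}
\|v\|_{L^q(D)}+\|v\|_{L^\infty(K\cap D)}<\delta.
\end{equation}
\end{defi}

\noindent Given $h\in L^\infty(D)$, we will use a bounded linear operator $S_0:L^n(D)\to C^{1/2}(\overline D)$ such that
\begin{equation}\label{def:S0}
(-\Delta-f'(h))S_0g=g\hbox{ in }D.
\end{equation}
To obtain it, we extend $h$ and $g$ by $0$ and solve the Dirichlet problem in a ball containing $\overline D$. By unique continuation, the Dirichlet eigenvalues decrease strictly with the radius. We can thus choose the ball so that $0$ is not an eigenvalue.

\begin{prop}\label{prop:cyl} Let $Q\subset\rr^m$ be a bounded open box such that $K$ does not meet $\rr^3\times\overline Q$. Then $c\one_Q(z)$ is $(D,K)$-absorbable for every $c\in\rr$.
\end{prop}

\noindent{\it Proof of Proposition \ref{prop:cyl}:} We fix $h\in L^\infty(D)$. We may assume that $c\neq0$. Replacing $W$ by $-W$ if necessary, we assume that $cc_0>0$, with $c_0$ as in \eqref{asymp:W}. Below, $o(1)$ refers to the limit $\eps\to0$.

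\medskip\noindent{\bf Step 1: the approximate solution.} We define $\ell$, $M$ and $\rho$ by
$$c\,\ell^m=c_0\,\eps^{\beta-3},\qquad M:=|\ln\eps|,\qquad\eps^{-\beta}(\rho/\eps)^{2-m}=M.$$
Since $m-2-\beta=\beta-3$, the number $\rho^{m-2}$ is a fixed multiple of $\ell^m/M$. We have $\eps=o(\rho)$, $\rho=o(\ell)$ and $\ell=o(1)$. Let $(z_i)$ be the points of $Q\cap\ell\zz^m$. We set
$$x^{(i)}:=\frac{(y,z-z_i)}{\eps},\qquad W_i(x):=\eps^{-\beta}W(x^{(i)}),\qquad\overline W_i(x):=\eps^{-\beta}\omega(x^{(i)}),$$
$$v_0:=\sum_iW_i-c\,(\mathcal G*\one_Q)(z),\qquad\hbox{so that}\quad-\Delta v_0=\sum_if(W_i)-c\one_Q.$$
Let $i(x)$ be the index of a point $z_i$ nearest to $z$. For $j\neq i(x)$, we have $|z-z_j|\geq\ell/2$. By \eqref{asymp:W}, $W_j(x)=(c+o(1))\ell^m\mathcal G(z-z_j)$, and in particular $|W_j(x)|\leq C\ell^2$. The sum over these $j$ is a Riemann sum for $c\,\mathcal G*\one_Q$, to which the points with $|z-z_j|\leq r$ contribute at most $Cr^2$. Therefore, uniformly in $x$,
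\begin{equation}\label{approx}
v_0=W_{i(x)}+o(1),\qquad\sum_{j\neq i(x)}|f(W_j)|=o(1).
\end{equation}
Let $\Sigma:=\{x\in D:\overline W_{i(x)}(x)\geq1/M\}$. There are $O(\ell^{-m})$ points $z_i$, so that
\begin{equation}\label{meas}
|\Sigma|\leq C(M\ell^2)^{\frac m{m-2}},\qquad\int_D\overline W_{i(x)}^{\,p}\,dx\leq C\ell^{-m}\eps^{m-\beta p}\leq C.
\end{equation}
In particular, $|\Sigma|$ is bounded by a positive power of $\eps$.

\medskip\noindent{\bf Step 2: the fixed point problem.} Let $\mathcal T_i:=\{|z-z_i|<\rho\}$. Let $\eta_i:=\eta((z-z_i)/\rho)$, where $\eta$ is a fixed cutoff function on $\rr^m$, equal to $1$ on the unit ball and supported in the ball of radius $2$. We choose $R_0\geq1$ with $D\subset B_{R_0}(0)$, and we set $R:=2R_0/\eps$. We look for a solution to \eqref{eq:v} of the form
$$v=v_0+\psi+\sum_i\eta_i\phi_i.$$
Here $(\psi,(\phi_i))$ belongs to the closed convex set $\mathcal C$ of families in $C(\overline D)$ such that
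\begin{equation}\label{def:C}
|\psi|\leq\delta,\qquad|\phi_i|\leq A\left(\Big\langle\frac{z-z_i}{\eps}\Big\rangle^{2-\kappa}+R^{32}\omega(x^{(i)})\right).
\end{equation}
The constants $\delta\in(0,1)$ and $A$ will be chosen independently of $\eps$. Given such a family, we set
$$g_i:=\one_{\mathcal T_i\cap D}\left(f(h+v)-f(W_i)-f'(W_i)\phi_i\right).$$
We apply $S_R$ to $\eps^2g_i$ in the variable $x^{(i)}$. This gives a function $\phi_i'$ with
\begin{equation}\label{inner}
-\Delta\phi_i'-f'(W_i)\phi_i'=g_i\hbox{ in }\{|y|<2R_0\}.
\end{equation}
We then set $\psi':=S_0g_0$, where
$$g_0:=f(h+v)-f(h)-f'(h)\psi-\sum_i\Big(f(W_i)+\eta_if'(W_i)\phi_i+g_i-[\Delta,\eta_i]\phi_i'\Big).$$
If $\psi'=\psi$ and $\phi_i'=\phi_i$ on $D$ for all $i$, then \eqref{def:S0} and \eqref{inner} give \eqref{eq:v} with $F=c\one_Q$. For fixed $\eps$, the map $(\psi,\phi_i)\mapsto(\psi',\phi_i')$ is continuous and compact, by interior elliptic estimates. We now show that it preserves $\mathcal C$.

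\medskip\noindent{\bf Step 3:} We claim that $\phi_i'$ satisfies \eqref{def:C} for a suitable $A$ and for $\eps$ small.

\smallskip\noindent{\it Proof of the claim:} In $\mathcal T_i\cap D$, we write $h+v=W_i+k+\phi_i$. By \eqref{approx}, $|k|\leq\|h\|_\infty+2$. We work in the variable $x^{(i)}$ for the rest of this step. On the image of $\mathcal T_i\cap D$,
$$\eps^2g_i=f'(W)k+\mathcal N_i,\qquad\mathcal N_i:=\eps^{-\beta}\mathcal N\left(W,\eps^\beta(k+\phi_i)\right),$$
and we extend both terms by $0$. The first one satisfies $\|f'(W)k\|_{*,R}\leq C_2$, with $C_2$ independent of $A$, $\delta$ and $\eps$. On the same set,
$$|k+\phi_i|\leq C_A\,\omega_R\qquad\hbox{and}\qquad\eps^\beta\leq CM^{-1}\omega.$$
The first bound for $\mathcal N$ in \eqref{ineq:f} gives
$$\frac{|\mathcal N_i|}{\omega_R}\leq C_A\eps^2\omega_R^{p-1}\leq C_A\left(M^{1-p}+\eps^2R^{32(p-1)}\right)\jz^{-\kappa}.$$
For a unit ball that meets the support of $\mathcal N_i$, the second bound and \eqref{int:W} give
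$$\int_{B_1(x)}|\mathcal N_i|\,dx'\leq C_A\eps^{\frac\beta2}\omega^{p-\frac32}\omega_R^{\frac32}\leq C_A\left(M^{-\frac12}+\eps^{\frac\beta2}R^{48}\right)\jz^{-\kappa}.$$
Since $n\geq200$, we have $32(p-1)<2$ and $\beta/2>48$. Hence $\|\mathcal N_i\|_{*,R}=o(1)$, uniformly in $i$ and on $\mathcal C$. The claim follows from Proposition \ref{prop:S}, with $A:=C_1(C_2+1)$.

\medskip\noindent{\bf Step 4:} We claim that $|\psi'|\leq\delta$ if $\delta$ is small and $\eps$ is small depending on $\delta$.

\smallskip\noindent{\it Proof of the claim:} Consider the shell $\{\rho/2<|z-z_i|<3\rho,\ |y|<2R_0\}$. We have $(\rho/\eps)^{-\kappa}=\eps^2M^{p-1}$, and $R^{32}\omega(x^{(i)})\leq C\eps^{\beta-32}M\leq\rho^2$ on the shell. By Step 3 and \eqref{inner},
$$|\phi_i|+|\phi_i'|\leq C\rho^2M^{p-1}\quad\hbox{and}\quad|\Delta\phi_i'|\leq CM^{p-1}$$
there. The gradient estimate at scale $\rho$ gives $|[\Delta,\eta_i]\phi_i'|\leq CM^{p-1}$ in $D$. With \eqref{approx}, we get the following bounds in $D$.
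\begin{itemize}
\item In $\mathcal T_i$, we have $g_0=-f(h)-f'(h)\psi+o(1)$, which is bounded.
\item Outside $\bigcup_i\mathcal T_i$, we have $|W_{i(x)}|\leq CM$, and so $|g_0|\leq CM^p$.
\item Outside $\Sigma$, all the $\eta_i$ vanish and $W_{i(x)}=o(1)$. Thus $g_0=\mathcal N(h,\psi)+o(1)$.
\end{itemize}
By \eqref{meas}, $M^p|\Sigma|^{1/n}=o(1)$. Therefore $\|\psi'\|_\infty\leq C\|g_0\|_{L^n(D)}\leq C\delta^p+o(1)$, with $C$ independent of $\delta$. As $p>1$, the claim follows.

\medskip\noindent{\bf Step 5: conclusion.} Schauder's theorem gives a fixed point in $\mathcal C$, and thus a bounded solution $v$ to \eqref{eq:v}. On the support of $\eta_i$, we have $\overline W_i\geq1$ for $\eps$ small, and $|\phi_i|\leq A(1+R^{32}\eps^\beta\overline W_i)\leq C\overline W_i$. Hence
$$|v|\leq C\,\overline W_{i(x)}+\delta+o(1)\hbox{ in }D.$$
By \eqref{meas}, the function $\overline W_{i(x)}$ is bounded in $L^p(D)$ and tends to $0$ in measure. It therefore tends to $0$ in $L^q(D)$. It also tends to $0$ uniformly on $K$, which is at positive distance from $\rr^3\times\overline Q$. Since $\delta$ is arbitrarily small, Proposition \ref{prop:cyl} follows.\qed

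\section{Absorption of general sources}\label{sec:general}

\begin{lem}\label{lem:ball} Let $B$ be an open ball and let $D$ be bounded and open. Every $F\in L^\infty(D)$ that vanishes on $B\cap D$ is $(D,\overline B)$-absorbable.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:ball}] A sum of two absorbable functions is absorbable: we take $v_1$ for $(F_1,h)$, then $v_2$ for $(F_2,h+v_1)$, and we add them. A bounded function $F$ that is a limit in $L^n(D)$ of absorbable functions $F_k$ is also absorbable. Indeed, given $h$, the equation $v_1=S_0(\mathcal N(h,v_1)-F+F_k)$ has a uniformly small solution for $k$ large, by contraction. This $v_1$ solves \eqref{eq:v} with source $F-F_k$, and we then absorb $F_k$ with $h+v_1$ in place of $h$.

\smallskip\noindent Without loss of generality, $B=B_r(0)$. Consider the slabs $\{t_1<x\cdot e<t_2\}$, where $|e|=1$ and $r<t_1<t_2$. After a rotation, the indicator of such a slab coincides on $D$ with a function $\one_Q(z)$ to which Proposition \ref{prop:cyl} applies with $K=\overline B$. It thus suffices to show that $F$ lies in the closed span of these indicators in $L^n(D)$.

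\smallskip\noindent Let $g\in L^{n/(n-1)}(D)$, extended by $0$, have integral $0$ on every such slab. A mollification of $g$ at scale $t$ has integral $0$ on every hyperplane that misses $\overline{B_{r+t}(0)}$. Helgason's support theorem \cite[Chapter I, Theorem 2.6]{helgason} states that a continuous compactly supported function with this property is supported in $\overline{B_{r+t}(0)}$. Letting $t\to0$, we find that $g=0$ almost everywhere outside $B$. So $\int_DFg\,dx=0$, and the Hahn--Banach theorem concludes the proof.\end{proof}

\noindent Conformal invariance turns this lemma into a way of moving a source.

\begin{lem}\label{lem:push} Let $B'\subset B$ be open balls, let $D\supset\overline B$ be bounded and open, and let $K$ be a compact set disjoint from $B$. Let $F,h\in L^\infty(D)$, with $F=0$ outside $B$. For every $\delta>0$, there are $v,F'\in L^\infty(D)$ such that $F'=0$ outside $B'$, \eqref{small:v} holds, and
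$$\Delta v+f(h+v)-f(h)=F-F'\hbox{ in }D.$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:push}] We may assume that $B'=B_{4r}(0)$. The inversion $\iota(x):=x/|x|^2$ maps $B\setminus\{0\}$ onto the complement of a closed ball $\hat B$, which contains $\iota(K)$. It maps $D\setminus\overline{B_r(0)}$ onto a bounded open set $\hat D$ at positive distance from $0$. The functions
$$\hat h:=|x|^{2-n}\,h\circ\iota,\qquad\hat F:=|x|^{-2-n}\,F\circ\iota$$
are bounded on $\hat D$, and $\hat F$ vanishes on $\hat B\cap\hat D$. We apply Lemma \ref{lem:ball} to $\hat F$ and $\hat h$, and we take the Kelvin transform of the result. This gives a bounded solution $v_1$ to \eqref{eq:v} in $D\setminus\overline{B_r(0)}$, as small as we wish in $L^q$ and on $K$. It is of class $C^1$, since its Laplacian is bounded. Let $\eta$ be smooth with values in $[0,1]$, equal to $0$ on $B_{2r}(0)$ and to $1$ outside $B_{3r}(0)$. Then $v:=\eta v_1$ has the required properties.\end{proof}

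\begin{prop}\label{prop:general} Let $D$ be bounded and open, and let $K$ be a compact set such that every component of $\rn\setminus K$ contains a point outside $\overline D$. Then every $F\in L^\infty(D)$ that vanishes near $K$ is $(D,K)$-absorbable.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:general}] We extend $F$ and $h$ by $0$. Since absorbable functions can be added, we may assume that $F$ vanishes outside an open ball $B^0$ disjoint from $K$. By hypothesis, there are open balls $B^0,\dots,B^k$ disjoint from $K$, such that consecutive balls intersect and $B^k\cap D=\emptyset$. We work in a large ball that contains $D$ and the closures of all the $B^j$.

\smallskip\noindent We set $F_0:=F$. For $j=0,\dots,k-1$, we apply Lemma \ref{lem:push} to $F_j$, with $B=B^j$, with a ball $B'\subset B^j\cap B^{j+1}$, and with $h+v_0+\dots+v_{j-1}$ in place of $h$. We get a small $v_j$ and a source $F_{j+1}$ that vanishes outside $B^{j+1}$. The sum $v:=\sum_jv_j$ solves \eqref{eq:v} with source $F-F_k$, and $F_k=0$ in $D$.\end{proof}

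\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:proofs}
We use a standard fact: the union of a compact set $K\subset\Omega$ with all the components of $\Omega\setminus K$ that are relatively compact in $\Omega$ is compact and full in $\Omega$. We call it the hull of $K$.

\begin{proof}[Proof of Theorem \ref{thm:2}] Taking hulls, we find an exhaustion $K=K_1\subset K_2\subset\cdots$ of $\Omega$ by full compact sets, each contained in the interior of the next. We construct functions $u_j$, $j\geq1$, such that $u_j$ and $\Delta u_j$ are in $L^\infty_{\rm loc}(\Omega)$ and $\Delta u_j+f(u_j)=F$ near $K_j$. We obtain $u_1$ by smoothing $u_0$ away from $K$ with a partition of unity, so that $u_1=u_0$ near $K$ and $\|w(u_1-u_0)\|_{L^q(\Omega)}<\delta/2$.

\smallskip\noindent Given $u_j$, we choose an open set $D$ with $K_{j+1}\subset D\Subset\Omega$. No component of $\rn\setminus K_j$ is contained in $\overline D$, since it would be a relatively compact component of $\Omega\setminus K_j$. We can thus apply Proposition \ref{prop:general} to the compact set $K_j$ and the source $F-\Delta u_j-f(u_j)$, with $h=u_j$. Let $v$ be the resulting function, and let $\eta\in C_c^\infty(D)$ be equal to $1$ near $K_{j+1}$. Then $u_{j+1}:=u_j+\eta v$ solves the equation near $K_{j+1}$. Since $w$ is bounded on $D$, we can arrange that
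$$\|u_{j+1}-u_j\|_{L^\infty(K_j)}+\|w(u_{j+1}-u_j)\|_{L^q(\Omega)}<2^{-j-1}\delta.$$
The sequence $(u_j)$ converges uniformly on each $K_i$, and its limit has all the required properties.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}] Assume that $\Omega\setminus\Omega'$ has no compact component, and let $K\subset\Omega'$ be compact. If $O$ is a component of $\Omega\setminus K$ that is relatively compact in $\Omega$, then $\partial O\subset K$. So $O\setminus\Omega'$ is compact and relatively open in $\Omega\setminus\Omega'$, and it must be empty. The hull of $K$ is therefore contained in $\Omega'$. By Theorem \ref{thm:2} with $F=0$, a solution in $\Omega'$ is a uniform limit on this hull of solutions in $\Omega$. Exhausting $\Omega'$ gives the first statement.

\smallskip\noindent Conversely, assume that $\Omega\setminus\Omega'$ has a compact component. Since $\Omega\setminus\Omega'$ is locally compact, it then has a nonempty compact and relatively open subset $E$. We may assume that $0\in E$. The set $\Omega'\cup E$ is open, and we choose a smooth bounded open set $O$ with $E\subset O\Subset\Omega'\cup E$. Then $\partial O\subset\Omega'$ and $\overline O\subset\Omega$.

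\smallskip\noindent We return to the normalization \eqref{eq:u}. By the Pohozaev identity, \eqref{def:poho} is the flux of a vector field that is divergence free wherever $u$ is a solution. Thus $P(u,O)=0$ for every solution in $\Omega$, and for every limit of such solutions in $C^2_{\rm loc}(\Omega')$. On the other hand, $u_*:=\beta^\beta|x|^{-\beta}$ is a solution in $\rnp\supset\Omega'$, and
$$P(u_*,O)=P(u_*,B_1(0))=\frac{\beta^n}{n}\,|\partial B_1(0)|\neq0.$$
So $u_*$ is not such a limit.\end{proof}

\section{Universal singularities}\label{sec:sing}

\begin{proof}[Proof of Theorem \ref{thm:3}] Let $\mathcal S$ be the set of solutions in $\Omega:=\ballp$. It is closed in $C(\Omega)$, so it is a Baire space. For $k\geq2$, we set
$$A_k:=\{|x|\leq k,\ {\rm dist}(x,\ell_0)\geq1/k\},\qquad A_k':=\{1/k\leq|x|\leq k\}.$$
We choose a sequence $(v_i)$ that is dense among the solutions in $\rn\setminus\ell_0$, and a sequence $(v_i')$ that is dense in $L^q_{\rm loc}(\rnp)$. The following subsets of $\mathcal S$ are open:
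\begin{align*}
\mathcal O_{i,k}&:=\{u:\ \|u_r-v_i\|_{L^\infty(A_k)}<1/k\hbox{ for some }r\in(0,1/k)\},\\
\mathcal O'_{i,k}&:=\{u:\ \|u_r-v_i'\|_{L^q(A_k')}<1/k\hbox{ for some }r\in(0,1/k)\},\\
\mathcal O^\pm_k&:=\{u:\ \pm u(x)>k\varphi(|x|)\hbox{ for some }0<|x|<1/k\}.
\end{align*}
We claim that they are dense. Let $u\in\mathcal S$, let $K:=\{t\leq|x|\leq1-t\}$ with $0<t<1/2$, and let $0<r<t/k$. The complement of $A_k$ is connected and contains $0$. Hence $K\cup rA_k$ is full in $\Omega$. We apply Theorem \ref{thm:2} on this set, with $F=0$ and with $u_0$ equal to $u$ near $K$ and to $r^{-\beta}v_i(\cdot/r)$ near $rA_k$. We obtain elements of $\mathcal O_{i,k}$ arbitrarily close to $u$ on $K$.

\smallskip\noindent For the other sets, we apply Theorem \ref{thm:2} on $K$ alone and use the $L^q$ estimate. For $\mathcal O_{i,k}'$, we take $u_0=r^{-\beta}v_i'(\cdot/r)$ on $rA_k'$. For $\mathcal O_k^\pm$, we take $u_0=\pm(k\varphi(|x|)+1)$ on a small ball in $B_r(0)\setminus\{0\}$. The claim follows. The intersection of all these sets is a dense $G_\delta$ subset of $\mathcal S$, and its elements satisfy (U1), (U2) and \eqref{growth}.

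\smallskip\noindent For the last assertion, we argue in the same way in the space of entire solutions, at infinity instead of $0$. We now require $r>k$ and $|x|>k$ in the definition of the open sets, and we replace $\varphi(|x|)$ by $\varphi(1/|x|)$. For density, we use the sets $\overline{B_t(0)}$ and $\overline{B_t(0)}\cup rA_k$ with $t\geq1$ and $r>kt$, which are full in $\rn$. Let $u$ be the Kelvin transform of an entire solution in the resulting $G_\delta$ set. Since the inversion preserves $\rn\setminus\ell_0$, the function $u$ has a universal singularity at $0$, and it satisfies \eqref{growth}. It solves \eqref{eq:u} in $\rnp$, and $|u|+|x||\nabla u|=O(|x|^{2-n})$ at infinity. Thus $P(u,B_r(0))$, which does not depend on $r$, tends to $0$ as $r\to\infty$. It is therefore identically zero.\end{proof}

\end{document}
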